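\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\def\e{\mathbf{e}}
\def\eps{\varepsilon}
\def\T{\mathsf{T}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\fM{\mathfrak{M}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\cY{\mathcal{Y}}
\def\vu{\mathbf{u}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\fl#1{\left\lfloor#1\right\rfloor}

\title[Weyl sums along level sets]{Two-parametric Weyl sums along level sets: exact exponents and averaging over progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

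\begin{document}

\begin{abstract}
Let $\Omega_{k,\rho}$ be the best exponent of $N$ in a bound for the Weyl sums with phase $xn+y\omega(n)$, $\omega\in\Z[T]$, $\deg\omega=k$, along almost all level sets of a $\rho$-H\"older function of $(x,y)$. We show that $\Omega_{k,\rho}\ge 1-\rho/\max\{6,k+2\}$. Equality holds for $k=2,3$ and all $\rho$, and for every $k$ when $\rho\le 3/(2k)$. For Lipschitz functions and large $k$ we obtain the saving $(3+o(1))/k^2$, three times that of C.~Chen and I.~E.~Shparlinski (2020). We also show that the exponent $3/4$, which was expected along almost all lines of slope one, fails for every $k\ge4$. Our method improves the pointwise Weyl exponent $1/(k(k-1))$ for $k\ge6$ as well, asymptotically by a factor of two, for denominators between $N^2$ and $N^{k-2}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Put $\e(z)=\exp(2\pi iz)$ and $\T_d=(\R/\Z)^d$. To a polynomial
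$$
\omega(T)=a_kT^k+\ldots+a_0\in\Z[T]
$$
of degree $k\ge2$ we attach the Weyl sums
$$
S_\omega(x,y;N)=\sum_{n=1}^N\e(xn+y\omega(n)).
$$
These sums exhibit square-root cancellation at almost every point $(x,y)$. Their maximum along a typical member of a family of curves is larger, because such a curve passes close to many rational points. Erdo\u{g}an and Shakan~\cite{ErdSha} met this problem, for the lines $y=\tau x+c$, in their study of fractal solutions of dispersive equations. Chen and Shparlinski~\cite{ChSh} extended it to level sets.

Let $0<\rho\le1$. A real function $f$ on $\T_2$ is \emph{$\rho$-H\"older} if $|f(\vu)-f(\vu')|$ is at most a constant times the $\rho$-th power of the distance between $\vu$ and $\vu'$. Following~\cite{ChSh}, let $\Omega_{k,\rho}$ be the infimum of those $\vartheta$ for which
\begin{equation}\label{eq:goal}
\sup_{(x,y)\in f^{-1}(z)}|S_\omega(x,y;N)|\le N^{\vartheta+o(1)},\qquad N\to\infty,
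\end{equation}
holds for every $\omega$ of degree $k$, every $\rho$-H\"older $f$, and almost all $z$ in the range of $f$. No uniformity in $\omega$, $f$ or $z$ is required.

We write $\Omega_k^{\R}$ for the same infimum when the level sets are replaced by the lines $y=\tau x+c$, $0\le x<1$, with any real $\tau$ and almost all $c$. We write $\varTheta_k$ for the special case $\omega(T)=T^k$, $\tau=1$.

\subsection{Previous results}
The main theorem of~\cite{ChSh} states that
\begin{equation}\label{eq:CS}
\Omega_{k,\rho}\le1-\frac{\rho}{2s_0(k)+2-\rho},
\end{equation}
where $s_0(k)$ is an explicit integer with $k(k-1)\le 2s_0(k)\le k(k-1)+O(\sqrt k)$.

Later work has dealt with special families of curves. Baker, Chen and Shparlinski~\cite{BCS} obtained the exponent $5/6$ for $\omega(T)=T^2$ along lines of any slope. For $\omega(T)=T^k$, $k\ge3$, and the single function $f(x,y)=x$, the maximal estimate of X.~Chen, Miao, Yuan and Zhao~\cite{CMYZ} gives the exponent
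\begin{equation}\label{eq:CMYZ}
1-\max\left\{2^{1-k},\frac{2}{k(k+1)}\right\}.
\end{equation}

Turning to lower bounds, Brandes, Parsell, Poulias, Shakan and Vaughan~\cite{BPPSV} proved that $\varTheta_2=\varTheta_3=3/4$. Brandes and Shparlinski~\cite{BrSh} showed that $\varTheta_k\ge3/4$ for all $k$, and suggested that $3/4$ is the true value in every degree.

For an individual polynomial of degree $k$ on the minor arcs, the standard saving in the exponent is
\begin{equation}\label{eq:classical}
\max\left\{2^{1-k},\frac1{k(k-1)}\right\},
\end{equation}
see~\cite[Lemma~2.4]{Vau}, \cite[Theorem~5]{Bourg} and the recent account in~\cite{Hu}.

\subsection{Set-up}
Throughout the paper,
$$
\kappa=\max\{6,k+2\}\qquad\text{and}\qquad K=k(k+1).
$$
For $k\le4$ put $\sigma(k,\rho)=2^{1-k}$. For $k\ge5$ and integers $2\le j\le k/2$ put
$$
\mu_j=\min\left\{1-\frac3k,\frac{j}{j+1}\right\},\qquad w_j=\fl{\frac{k}{j\mu_j}},
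$$
and
$$
\sigma(k,\rho)=\max\left\{2^{1-k},\ \max_{2\le j\le k/2}\frac{1+\mu_j+(1-1/w_j)\rho}{K+2}\right\}.
$$
If $k\ge12$ and $j=\lfloor\sqrt k\rfloor$, then $\mu_j=j/(j+1)$ and $w_j\ge j+1$. Hence
\begin{equation}\label{eq:sigma}
\sigma(k,\rho)\ge\frac{2+\rho-(1+\rho)k^{-1/2}}{k^2+k+2},\qquad k\ge12.
\end{equation}

\subsection{New results}

\begin{theorem}\label{thm:main}
For every $k\ge2$ and $0<\rho\le1$,
$$
1-\frac\rho\kappa\le\Omega_{k,\rho}\le1-\min\left\{\frac\rho\kappa,\ \sigma(k,\rho)\right\}.
$$
Both bounds, taken with $\rho=1$, also hold for $\Omega_k^\R$.
\end{theorem}

The two bounds meet whenever $\rho\le\kappa\,\sigma(k,\rho)$. Since $\mu_2\ge1/2$ for $k\ge6$, we obtain the following exact values.

\begin{cor}\label{cor:exact}
We have $\Omega_{2,\rho}=\Omega_{3,\rho}=1-\rho/6$ for all $0<\rho\le1$, and $\Omega_{4,\rho}=1-\rho/6$ for $\rho\le3/4$. For every $k\ge5$,
$$
\Omega_{k,\rho}=1-\frac{\rho}{k+2}\qquad\text{if }\rho\le\frac3{2k}.
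$$
As $k\to\infty$, this range can be extended to $\rho\le(2+o(1))/k$.
\end{cor}

Theorem~\ref{thm:main} is stronger than~\eqref{eq:CS} for all $k$ and $\rho$. For $\rho=1$ the two upper bounds have the form $1-1/A$, with the following values of $A$ (rounded up).
\begin{center}
\begin{tabular}{c|ccccccccc}
$k$&2&3&4&5&6&7&8&9&10\\ \hline
Bound~\eqref{eq:CS}&7&11&17&25&37&49&63&81&99\\
Theorem~\ref{thm:main}&6&6&8&14.33&18.86&24.12&30.11&36.8&44.38
\end{tabular}
\end{center}
For large $k$, our saving is $(3+o(1))/k^2$ by~\eqref{eq:sigma}. The choice $j=2$ shows that $\sigma(k,1)>2/K$ for all $k\ge5$. So for these $k$ we also improve the exponent~\eqref{eq:CMYZ}, and we do so for all polynomials $\omega$ and all Lipschitz functions $f$.

The next result shows that $\varTheta_k>3/4$ for all $k\ge4$, contrary to the expectation in~\cite{BrSh}.

\begin{theorem}\label{thm:theta}
For every $k\ge2$ we have $\varTheta_k\ge k/(k+1)$.
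\end{theorem}

Finally, our method gives a bound for individual sums.

\begin{theorem}\label{thm:Weyl}
Let $k\ge3$ and $1<\theta\le2-3/(k+1)$. Let $F\in\R[T]$ have degree $k$ and leading coefficient $\alpha$. If $|\alpha-a/q|\le q^{-2}$ with $\gcd(a,q)=1$ and $N^\theta\le q\le N^{k-\theta}$, then, uniformly in $F$,
$$
\left|\sum_{n=1}^N\e(F(n))\right|\le N^{1-\theta/K+o(1)}.
$$
\end{theorem}

With the largest $\theta$, the saving is $(2k-1)/(k(k+1)^2)$. This exceeds~\eqref{eq:classical} for all $k\ge6$, and is asymptotically twice as large.

We now outline the method. A large sum remains large on many progressions $r+dm$, $1\le m\le L$. Each pair $(d,r)$ therefore produces a large sum of length $L$, and the Vinogradov mean value theorem limits how many different such sums exist. Averaging over $r$ alone is Vinogradov's method. It was applied to minor arc mean values by Wooley~\cite{Wool12}, and this is the source of~\eqref{eq:CMYZ}. Dilation by primes is familiar from the theory of smooth Weyl sums; see also~\cite{Wool95} for classical sums and~\cite{ChDi} for a recent study of the fibres of such dilations. The new point is that the two highest coefficients of the short sum determine the fraction $r/d$, even when $d$ is much larger than $L$ (Lemmas~\ref{lem:good} and~\ref{lem:elim}). This lets us use almost $N^2$ progressions instead of $N$.

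\section{Preparations}

\subsection{Notation and conventions}
We use $\ll$, $\gg$, $\asymp$ and $O$ in the usual way. The implied constants may depend on $\omega$, $f$ and the fixed exponents. The bound $U\le N^{A+o(1)}$ means that $U\ll_\eps N^{A+\eps}$ for every $\eps>0$, and lower bounds are read similarly. The integer $N$ is always large, $p$ is a prime, $\lambda$ is Lebesgue measure, and $\|\xi\|$ is the distance from $\xi$ to $\Z$.

Let
$$
S^*(x,y)=\max_{\cI}\left|\sum_{n\in\cI}\e(xn+y\omega(n))\right|,
$$
where $\cI$ runs over the subintervals of $[1,N]$, and put
$$
\cL(\delta)=\{(x,y)\in[0,1]^2:~S^*(x,y)\ge N^{1-\delta}\}.
$$
We divide $[0,1]^2$ into $N^2$ squares of side $1/N$, which we call \emph{cells}. The major arcs of height $Z$ are
$$
\fM(Z)=\{\xi\in\R:~\|q\xi\|\le ZN^{-k}\text{ for some integer }1\le q\le Z\}.
$$
Note that $a_ky\in\fM(Z)$ implies $y\in\fM(|a_k|Z)$.

\subsection{Mean values and completion}
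We use the Vinogradov mean value theorem~\cite{BDG,Wool16} at the critical exponent:
\begin{equation}\label{eq:MVT}
\int_{\T_k}\left|\sum_{m=1}^L\e(\gamma_1m+\ldots+\gamma_km^k)\right|^Kd\gamma\le L^{K/2+o(1)}.
\end{equation}
For any complex numbers $b_m$, orthogonality gives
\begin{equation}\label{eq:compl}
\max_{\cI\subseteq[1,L]}\left|\sum_{m\in\cI}b_m\right|\le\int_0^1\left|\sum_{m=1}^Lb_m\e(\xi m)\right|\min\{L,\|\xi\|^{-1}\}\,d\xi.
\end{equation}

Divide $\T_k$ into $L^{K/2}$ \emph{boxes} with sides $L^{-1},\ldots,L^{-k}$. Put
$$
V(\gamma)=\max_{\cI\subseteq[1,L]}\left|\sum_{m\in\cI}\e(\gamma_1m+\ldots+\gamma_km^k)\right|,\qquad V(B)=\sup_{\gamma\in B}V(\gamma).
$$

\begin{lemma}\label{lem:boxes}
We have $\sum_BV(B)^K\le L^{K+o(1)}$, where $B$ runs over all boxes.
\end{lemma}

\begin{proof}
The phases attached to two points of one box differ by a function of variation $O(1)$ on $[1,L]$. By partial summation, $V(B)\ll V(\gamma)$ for every $\gamma\in B$. So the sum is $O(L^{K/2}\int V(\gamma)^Kd\gamma)$. Now apply~\eqref{eq:compl}, Minkowski's inequality and~\eqref{eq:MVT}.
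\end{proof}

\begin{lemma}\label{lem:row}
The points of $\cL(\delta)$ with $y$ in a given interval of length $N^{-k}$ meet at most $N^{2\delta+o(1)}$ cells.
\end{lemma}

\begin{proof}
Fix $y_0$ in the interval. If $(x,y)$ is such a point, partial summation gives $S^*(x',y_0)\gg N^{1-\delta}$ whenever $|x'-x|\le1/N$. On the other hand, $\int_0^1S^*(x',y_0)^2dx'\ll N\log^2N$ by~\eqref{eq:compl} and Parseval's identity. This bounds the number of columns of cells. The number of rows is $O(1)$.
\end{proof}

\subsection{Averaging over progressions}\label{sec:prog}
Fix a real $0<\mu<1$ and an integer $t\ge1$ with
\begin{equation}\label{eq:mut}
(k+1)\mu+(k-1)\mu/t<k-2.
\end{equation}
Put
$$
D=N^\mu,\qquad P=D^{1/t},\qquad L=\fl{N/D},\qquad C_0=2^{t(t+1)/2}.
$$
Let $\cD$ be the set of products $d=p_1\cdots p_t$ of primes with $2^{u-1}P<p_u\le2^uP$ for $u=1,\ldots,t$. Then $\#\cD=D^{1+o(1)}$, and $D<d\le C_0D$ for $d\in\cD$.

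For a real polynomial $F$ of degree at most $k$, let $B_F(d,r)$ be the box containing
$$
\left(d^iF^{(i)}(r)/i!\right)_{i=1}^k\pmod1 .
$$
This is the vector of nonconstant coefficients of $F(r+dT)$. For a fixed $d\in\cD$, each $n\in[1,N]$ has exactly $L$ representations $n=r+dm$ with $1\le m\le L$, and in all of them $|r|\le C_0N$. Hence, for any interval $\cI\subseteq[1,N]$,
\begin{equation}\label{eq:average}
\left|\sum_{n\in\cI}\e(F(n))\right|\le\frac1L\sum_{|r|\le C_0N}V(B_F(d,r)).
\end{equation}

Put $H=ND\log N$ and $\eta=NL^{-k}\log N$. We call $d\in\cD$ \emph{good for $\alpha$} if
$$
\|h\alpha d^{k-1}\|>\eta\qquad\text{for all integers }1\le h\le H.
$$

\begin{lemma}\label{lem:good}
If $\alpha\notin\fM(2^kH)$, then all but $o(\#\cD)$ elements of $\cD$ are good for $\alpha$, uniformly in $\alpha$.
\end{lemma}

\begin{proof}
Let $\eta_u=\eta P^{-(t-u)(k-1)}$. We choose $p_1,\ldots,p_t$ in turn so that
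\begin{equation}\label{eq:induct}
\|h\alpha(p_1\cdots p_u)^{k-1}\|>\eta_u\qquad\text{for all }1\le h\le H.
\end{equation}
For $u=0$ this follows from the hypothesis, since $\eta_0=H(DL)^{-k}\le2^kHN^{-k}$. For $u=t$ it says that $d$ is good. It is thus enough to show that each step excludes only $O(1)$ primes.

Assume~\eqref{eq:induct} for $u-1$ and put $\xi=\alpha(p_1\cdots p_{u-1})^{k-1}$. For each excluded prime $p$ there are integers $b_p$ and $1\le h_p\le H$ with $|h_pp^{k-1}\xi-b_p|\le\eta_u$. For two such primes, \eqref{eq:mut} gives
$$
|b_ph_{p'}p'^{\,k-1}-b_{p'}h_pp^{k-1}|\le2\eta H(2^tP)^{k-1}
=N^{2+\mu-k(1-\mu)+(k-1)\mu/t+o(1)}<1.
$$
So all the fractions $b_p/(h_pp^{k-1})$ are equal to one reduced fraction $b/g$, with $1\le g\le H(2^tP)^{k-1}$.

If some excluded prime $p$ does not divide $g$, then $g\mid h_p$. In that case $g\le H$ and $|g\xi-b|\le\eta_uP^{1-k}=\eta_{u-1}$, contrary to our assumption. Hence every excluded prime divides $g$. But $g$ has only $O(1)$ prime factors larger than $P$.
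\end{proof}

\begin{lemma}\label{lem:elim}
Let $d,d'\in\cD$, with $d$ good for $\alpha$. Suppose that a real $\alpha'$ and integers $v,v'\ll N$ satisfy
$$
\|\alpha d^k-\alpha'd'^{\,k}\|\ll L^{-k},\qquad\|\alpha d^{k-1}v-\alpha'd'^{\,k-1}v'\|\ll L^{1-k}.
$$
Then $dv'=d'v$.
\end{lemma}

\begin{proof}
Put $h=dv'-d'v$, so that $h\ll ND$. The identity
$$
h\alpha d^{k-1}=v'(\alpha d^k-\alpha'd'^{\,k})-d'(\alpha d^{k-1}v-\alpha'd'^{\,k-1}v')
$$
shows that $\|h\alpha d^{k-1}\|\ll NL^{-k}$. As $d$ is good, $h=0$.
\end{proof}

To keep different points $(x,y)$ apart we use the Loomis--Whitney inequality~\cite{LW}. It states that a finite subset $A$ of a product of $w$ sets satisfies $(\#A)^{w-1}\le\prod_{v=1}^w\#\pi_v(A)$, where $\pi_v$ forgets the $v$-th coordinate.

\begin{lemma}\label{lem:LW}
Let $w\ge2$, and let $q_1,\ldots,q_w$ be pairwise coprime positive integers with product at most $N^k$. Let $\cA,\cA_1,\ldots,\cA_w$ be finite subsets of $\R/\Z$, where $\cA$ is $N^{-k}$-separated. Suppose that, for each $v$, every point of $\cA$ is within $O(N^{-k})$ of $\cA_v+q_v^{-1}\Z$. Then
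$$
(\#\cA)^{1-1/w}\ll\sum_{v=1}^w\#\cA_v.
$$
\end{lemma}

\begin{proof}
Choose a multiple $M\in[N^k,2N^k]$ of $q_1\cdots q_w$. The map $\alpha\mapsto\fl{M\alpha}$ sends $\cA$ injectively onto a set $A\subseteq\Z/M\Z$. Let $G_v$ be the subgroup of order $q_v$. By hypothesis, $A$ meets $O(\#\cA_v)$ cosets of $G_v$.

The sum $G=G_1+\ldots+G_w$ is direct. Let $A'$ be the part of $A$ in one coset of $G$. By the Loomis--Whitney inequality, $(\#A')^{1-1/w}$ is at most the sum over $v$ of the number of cosets of $G_v$ which meet $A'$. Now sum over the cosets of $G$ and use the subadditivity of $s\mapsto s^{1-1/w}$.
\end{proof}

\subsection{Complete sums}
We sort the residue classes according to their $p$-adic distance from the zeros of $\omega''$.

\begin{lemma}\label{lem:complete}
Let $\eps>0$. For each $q\ge1$, the set $\Z/q\Z$ can be partitioned into $O(q^\eps)$ sets $\cE$ with the following properties. Each $\cE$ lies in one residue class modulo a divisor $g=g(\cE)$ of $q$. Moreover, for $\gcd(a,q)=1$ and $h\in\Z$, the sums
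$$
c(h)=\frac1q\sum_{n\in\cE}\e\left(\frac{a\omega(n)+hn}q\right)
$$
satisfy $c(h)\ll q^\eps g^{-1}q_1^{-1/2}$, where $q_1=q/\gcd(q,g^k)$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem it suffices to treat $q=p^i$. We construct at most $k(i+1)$ sets, each with some $g=p^\nu$, such that
\begin{equation}\label{eq:local}
c(h)\ll p^{-\nu}\min\{1,p^{(k\nu-i)/2}\}.
\end{equation}

For a class $b+p^\nu\Z$ write $\omega''(b+p^\nu T)=p^uW(T)$, where $W\in\Z[T]$ is nonzero modulo $p$. The leading coefficient shows that $p^u\ll p^{(k-2)\nu}$. We start with the class $\Z$, at level $\nu=0$. A class selected at a level $\nu<i$ gives the set
$$
\cE=\{b+p^\nu z:~p\nmid W(z)\},
$$
and its subclasses corresponding to the roots of $W$ modulo $p$ are selected at level $\nu+1$. A class selected at level $i$ is itself one of the sets $\cE$. These sets partition $\Z/p^i\Z$.

If $z_0$ is a root of $W$ modulo $p$ of multiplicity $m$, then the coefficient of $T^m$ in $W(z_0+pT)$ has valuation $m$, and the higher coefficients have larger valuation. So the polynomial attached to this subclass has degree at most $m$ modulo $p$. By induction, these degrees add up to at most $k-2$ at each level. Hence each level has at most $k$ selected classes.

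Put $s=i-2\nu-u$. If $s\le0$, then~\eqref{eq:local} follows from the trivial bound $|c(h)|\le p^{-\nu}$. Let $s\ge1$. With $\e$ denoting the standard character of $\Q_p$, we have
$$
|c(h)|=p^{-\nu}|J|,\qquad J=\int_{z\in\Z_p,\ p\nmid W(z)}\e(F(z)/p^s)\,dz,
$$
for a polynomial $F\in\Q[T]$ with $F(0)=0$ and $F''=aW$. It remains to prove that $J\ll p^{-s/2}$.

Let $v$ be the $p$-adic valuation of $k!$, and put $l=\lceil s/2\rceil+v$. The coefficients of $F$ of degree at least two lie in $p^{-v}\Z_p$. So $F/p^s$ is linear modulo $\Z_p$ on each class modulo $p^l$, and only those $z$ with $F'(z)\in p^{s-l}\Z_p$ contribute to $J$. By Taylor's formula, $F'$ is an isometry on each class modulo $p^{v+1}$ on which $W$ is a unit. For $p\le k$ this already gives $J\ll p^{l-s}\ll p^{-s/2}$.

Now let $p>k$. Then $v=0$, and $J=0$ unless $F\in\Z_p[T]$. For $s=1$ we apply the Weil bound, noting that $F$ has degree between $2$ and $k$ modulo $p$ and that at most $k$ residues are omitted. For $s\ge2$, the polynomial $F'$ has at most $k-1$ roots modulo $p$. So the contributing $z$ fill at most $k-1$ classes modulo $p^{\fl{s/2}}$, which settles the case of even $s$. If $s$ is odd, the average over each such class is a nondegenerate quadratic Gauss sum modulo $p$, and this gives the missing factor $p^{-1/2}$.
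\end{proof}

\subsection{Large values on the major arcs}

\begin{lemma}\label{lem:major}
Fix $0<\delta\le1/\kappa$ and $\eps>0$, and let $1\le Z\le N^{2-k\delta-\eps}$. The points of $\cL(\delta)$ with $y\in\fM(Z)$ meet at most $N^{\kappa\delta+o(1)}$ cells.
\end{lemma}

\begin{proof}
Let $(x,y)$ be such a point. Write $y=a/q+\beta$ with $\gcd(a,q)=1$, $q\le Z$ and $q|\beta|N^k\le Z$, and put $\psi(s)=xs+\beta\omega(s)$. We discard the terms with $n\le N^{1/2}$, split the rest dyadically, and use the partition of Lemma~\ref{lem:complete}. This gives a set $\cE$ and an interval $\cI\subseteq[M,2M]\cap[1,N]$, with $M\ge N^{1/2}$, such that
$$
\Sigma=\sum_{\substack{n\in\cI\\ n\bmod q\in\cE}}\e(xn+y\omega(n))
=\sum_{h\bmod q}c(h)\sum_{n\in\cI}\e(\psi(n)-hn/q)
$$
satisfies $|\Sigma|\ge N^{1-\delta+o(1)}$. Since trivially $|\Sigma|\le N/g+1$, we have $g\le N^{\delta+o(1)}$. So $\Lambda=\max_h|c(h)|\le g^{k/2-1}q^{-1/2}N^{o(1)}$ satisfies
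\begin{equation}\label{eq:negl}
\Lambda q\le\Lambda(qZ)^{1/2}\le N^{1-\delta-\eps/2+o(1)}.
\end{equation}

On $\cI$ we have $|\psi''|\asymp|\beta|M^{k-2}$, so $\psi'$ is monotonic. The truncated Poisson formula~\cite[Lemma~4.2]{Vau}, applied to each inner sum, gives
$$
\Sigma=\sum_hc(h)I(h)+O(\Lambda q\log N),\qquad I(h)=\int_\cI\e(\psi(s)-hs/q)\,ds.
$$
Here $h$ runs over the integers for which $h/q$ is within distance $2$ of $\psi'(\cI)$. By the first derivative test, the terms at distance at least $1/q$ contribute $O(\Lambda q\log N)$. There remain $O(1+q|\beta|M^{k-1})$ terms. If $q|\beta|M^{k-1}\ge1$, then by the second derivative test they contribute
$$
\ll\Lambda q|\beta|M^{k-1}(|\beta|M^{k-2})^{-1/2}\ll\Lambda(qZ)^{1/2},
$$
and~\eqref{eq:negl} contradicts the lower bound for $\Sigma$. Hence only $O(1)$ terms remain, and one of them satisfies $|c(h)I(h)|\ge N^{1-\delta+o(1)}$.

By~\cite[Theorem~7.3]{Vau},
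$$
I(h)\ll N\left(1+N|x-h/q|+N^k|\beta|\right)^{-1/k}.
$$
It follows that
$$
1+N|x-h/q|+N^k|\beta|\le X^k,\qquad X=|c(h)|N^{\delta+o(1)}.
$$
In particular $X\ge1$. Also $X^k\le N$, so $|\beta|\le1/N$. The points belonging to a given choice of $q$, $a$, $\cE$ and $h\bmod q$ therefore meet $O(X^k)=O(X^\kappa)$ cells. The total number of cells is at most
$$
N^{\kappa\delta+o(1)}\sum_{q\le Z}\sum_\cE\sum_a\sum_{h\bmod q}|c(h)|^\kappa .
$$

Parseval's identity gives $\sum_h|c(h)|^2\le1/g$, and there are $O(q)=O(g^kq_1)$ values of $a$. By Lemma~\ref{lem:complete} and the definition of $\kappa$,
$$
\sum_a\sum_{h\bmod q}|c(h)|^\kappa\le N^{o(1)}g^{k+1-\kappa}q_1^{2-\kappa/2}\le\frac{N^{o(1)}}{gq_1}.
$$
As $q/q_1$ divides $g^k$, each pair $(g,q_1)$ comes from at most $N^{o(1)}$ pairs $(q,\cE)$. Summing over $g,q_1\le N^2$ completes the proof.
\end{proof}

\subsection{Large values on the minor arcs}

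\begin{lemma}\label{lem:minor}
Let $k\ge5$, $2\le j\le k/2$ and $w\ge2$ be integers, and suppose that
$$
\frac14<\mu<\min\left\{1-\frac3k,\frac j{j+1}\right\},\qquad wj\mu<k,\qquad0<\delta<\frac3{K+2}.
$$
Let $R$ be the number of cells met by the points of $\cL(\delta)$ with $a_ky\notin\fM(2^kN^{1+\mu}\log N)$. Then
$$
R^{1-1/w}\le N^{(K+2)\delta-1-\mu+o(1)}.
$$
\end{lemma}

\begin{proof}
We may assume that $R\ge1$. Since $\mu(2k+2)/3>1$, there is an integer $t$ with
$$
\mu k(k-1)/3<t\le\mu(K+2)/3.
$$
Then~\eqref{eq:mut} holds and $\mu/t>\delta$. We use the notation of Section~\ref{sec:prog}.

\emph{Step 1: a separated set.} For a point $\vu=(x,y)$ write $\alpha(\vu)=a_ky$. Divide $\R/\Z$ into arcs of length $N^{-k}$. By Lemma~\ref{lem:row}, the values of $\alpha$ at the points under consideration meet at least $RN^{-2\delta+o(1)}$ arcs. So we can choose a nonempty set $\cY$ of these points, with
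\begin{equation}\label{eq:Y}
\#\cY\ge RN^{-2\delta+o(1)},
\end{equation}
whose values $\alpha(\vu)$ are $N^{-k}$-separated modulo $1$.

\emph{Step 2: thinning.} For $d\in\cD$, call two points \emph{$d$-close} if $\alpha(\vu)-\alpha(\vu')$ is within $(2/N)^k$ of $d^{-j}\Z$. Among the points $\vu\in\cY$ for which $d$ is good for $\alpha(\vu)$, choose a maximal subset $\cY(d)$ with no two distinct points $d$-close. We claim that
\begin{equation}\label{eq:thin}
\sum_{d\in\cD}\#\cY(d)\gg\#\cD\,(\#\cY)^{1-1/w}.
\end{equation}

Pick $d_1,\ldots,d_w\in\cD$ independently and uniformly at random. With probability $1-o(1)$ they are pairwise coprime. By Lemma~\ref{lem:good} and Markov's inequality, with probability $1-o(1)$ they are all good for at least half of the points of $\cY$. When both events occur, we apply Lemma~\ref{lem:LW} to the values of $\alpha$ at these points, with $q_v=d_v^j$ and $\cA_v=\alpha(\cY(d_v))$. Its hypotheses follow from $wj\mu<k$ and the maximality of $\cY(d_v)$. We get $(\#\cY)^{1-1/w}\ll\sum_v\#\cY(d_v)$, and taking expectations proves~\eqref{eq:thin}.

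\emph{Step 3: many large boxes.} Put $\omega_i=\omega^{(i)}/i!\in\Z[T]$. Let $\cR(d)$ be the set of integers $r$ with
$$
|r|\le C_0N\qquad\text{and}\qquad\gcd\left(d,\omega_j(r)\cdots\omega_{k-1}(r)\right)=1.
$$
The second condition removes only $O(N/P)=o(N^{1-\delta})$ values of $r$. For $\vu=(x,y)$ write $B(\vu,d,r)=B_F(d,r)$ with $F(T)=xT+y\omega(T)$. By~\eqref{eq:average} and H\"older's inequality, every $\vu\in\cY(d)$ satisfies
\begin{equation}\label{eq:large}
\sum_{r\in\cR(d)}V(B(\vu,d,r))^K\gg N^{1-K\delta}L^K.
\end{equation}

\emph{Step 4: the boxes are distinct.} Suppose that $B(\vu,d,r)=B(\vu',d',r')$, where $\vu\in\cY(d)$, $r\in\cR(d)$, $\vu'\in\cY(d')$ and $r'\in\cR(d')$. Write $\alpha=\alpha(\vu)$ and $\alpha'=\alpha(\vu')$. For $i\ge2$, the $i$-th coordinates give
\begin{equation}\label{eq:coord}
\|yd^i\omega_i(r)-y'd'^{\,i}\omega_i(r')\|\le L^{-i}.
\end{equation}
We take $i=k$ and $i=k-1$, and multiply the latter relation by $a_k$. Lemma~\ref{lem:elim} then applies with $v=\omega_{k-1}(r)=ka_kr+a_{k-1}$ and $v'=\omega_{k-1}(r')$, and gives $v/d=v'/d'$. Both fractions are reduced, so $d=d'$ and $r=r'$.

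By~\eqref{eq:coord} with $i=k$, we can now write
$$
\alpha-\alpha'=b/d^k+\xi,\qquad b\in\Z,\quad|\xi|\le(dL)^{-k}\le(2/N)^k.
$$
For $j\le i<k$, multiplying~\eqref{eq:coord} by $a_k$ gives
$$
\left\|\frac{b\,\omega_i(r)}{d^{k-i}}\right\|\ll L^{-i}+|\xi|D^iN^{k-i}\ll L^{-j}=o(1/d),
$$
where we used $\mu<j/(j+1)$. If $d^{k-i-1}\mid b$, then this fraction lies in $d^{-1}\Z$, so it must be an integer. As $\gcd(d,\omega_i(r))=1$, we get $d^{k-i}\mid b$. Descending from $i=k-1$ to $i=j$, we find that $d^{k-j}\mid b$. Thus $\vu$ and $\vu'$ are $d$-close, and so $\vu=\vu'$.

\emph{Step 5: conclusion.} Sum~\eqref{eq:large} over $d\in\cD$ and $\vu\in\cY(d)$. By Step 4 no box occurs twice. Hence~\eqref{eq:thin} and Lemma~\ref{lem:boxes} give
$$
(\#\cY)^{1-1/w}N^{1+\mu-K\delta}\le N^{o(1)}.
$$
The result now follows from~\eqref{eq:Y}.
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem~\ref{thm:main}: the upper bound}\label{sec:upper}
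Fix $0<\delta<\min\{\rho/\kappa,\sigma(k,\rho)\}$. We first show that, for some $\eps>0$,
\begin{equation}\label{eq:cover}
\cL(\delta)\text{ meets }O(N^{\rho-\eps})\text{ cells}.
\end{equation}

Suppose that $\delta<2^{1-k}$. If $a_ky\notin\fM(N)$, then Dirichlet's theorem gives a reduced fraction $a/q$ with $|a_ky-a/q|\le q^{-2}$ and $N<q\le N^{k-1}$. By Weyl's inequality~\cite[Lemma~2.4]{Vau}, the sum over any interval of $M\le N$ integers is then at most
$$
M^{1+o(1)}\left(q^{-1}+M^{-1}+qM^{-k}\right)^{2^{1-k}}\le N^{1-2^{1-k}+o(1)}.
$$
So every point of $\cL(\delta)$ has $y\in\fM(|a_k|N)$. Since $k\delta<1$ and $\kappa\delta<\rho$, Lemma~\ref{lem:major} gives~\eqref{eq:cover}.

Otherwise $k\ge5$. We can then choose $j$, $w=w_j\ge2$, and $\mu$ slightly smaller than $\mu_j\ge2/5$, such that
$$
(K+2)\delta<1+\mu+(1-1/w)\rho.
$$
The hypotheses of Lemma~\ref{lem:minor} hold, and it gives $R\ll N^{\rho-\eps}$ for some $\eps>0$. The other points of $\cL(\delta)$ have $y\in\fM(Z)$ with $Z\ll N^{1+\mu}\log N$. As $1+\mu<2-3/k<2-k\delta$, Lemma~\ref{lem:major} applies to them. This proves~\eqref{eq:cover}.

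Now let $f$ be $\rho$-H\"older on $[0,1]^2$; periodicity is not needed. The image of a cell has measure $O(N^{-\rho})$, so $\lambda(f(\cL(\delta)))\ll N^{-\eps}$. By the Borel--Cantelli lemma, almost every $z$ lies in $f(\cL(\delta))$ for only finitely many $N=2^i$. Since $S^*$ controls all shorter sums, \eqref{eq:goal} holds with $\vartheta=1-\delta$. Letting $\delta$ increase gives the upper bound. The choice $f(x,y)=y-\tau x$ covers $\Omega_k^\R$. \qed

\subsection{Proof of Theorem~\ref{thm:main}: the lower bound}

\subsubsection{Points with large sums}
Take $\omega(T)=T^k$. Suppose that $qx,qy\in\Z$, and let $G=q^{-1}S_\omega(x,y;q)$. The partial sums of the sequence $\e(xn+yn^k)-G$ are at most $2q$ in modulus. So partial summation gives
\begin{equation}\label{eq:near}
|S_\omega(x+\xi,y;N)|\ge\tfrac45|G|N-4q\qquad\text{for }|\xi|\le1/(10N).
\end{equation}

We use the points $(x,y)=(l/p,a/p^m)$ with $p>k$ and $p\nmid a$, where $m=1$ or $m=k$, and $q=p^m$.

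If $m=k$, then $G=1/p$. Indeed, the terms with $p\nmid n$ cancel under the shifts of $n$ by multiples of $p^{k-1}$, and the other terms are equal to $1$. This classical evaluation is also behind a lower bound for Hausdorff dimension in~\cite{ChSh-AM}.

If $m=1$, then $\sum_{l\bmod p}|G|^2=1$ for each $a$, while $|G|\le kp^{-1/2}$ by the Weil bound. So $|G|\ge p^{-1/2}/2$ for $\gg p^2$ pairs $(l,a)$. By the symmetry $(l,a)\mapsto(-l,-a)$, for large $p$ this remains true under the restriction $0<l<p/2$.

Fix $m\in\{1,k\}$ and let $P$ be large. Let $\cU$ be the set of the above points with $P<p\le2P$, $0<l<p/2$ and $0<a<p^m$. If $m=1$, we keep only those with $|G|\ge p^{-1/2}/2$. Then
$$
U=\#\cU\asymp P^{m+2}/\log P.
$$
Put $N=\lceil U^{1/\rho}\rceil$. To $\vu=(x,y)\in\cU$ we attach the segment $[x,x+1/(10N)]\times\{y\}$. By~\eqref{eq:near}, at every point of this segment
\begin{equation}\label{eq:segment}
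|S_\omega|\ge\begin{cases}N^{1-\rho/6+o(1)},&m=1,\\ N^{1-\rho/(k+2)+o(1)},&m=k.\end{cases}
\end{equation}

\subsubsection{Choice of the function}
If $\rho=1$, put $W=0$. If $\rho<1$, let $W$ be the Weierstrass function
$$
W(x)=\sum_{\nu=0}^\infty b^{-\nu\rho}\cos(2\pi b^\nu x),
$$
where $b$ is a large integer. It is $\rho$-H\"older. Comparing the $\nu$-th term with the others, we see that its oscillation on any interval of length $b^{-\nu}$ is at least
$$
b^{-\nu\rho}\left(2-\frac{2\pi}{b^{1-\rho}-1}-\frac2{b^\rho-1}\right)\ge b^{-\nu\rho}.
$$
For $1\le\tau\le2$ define the $\rho$-H\"older function
$$
f_\tau(x,y)=\|y\|+\tau\|x\|+W(x)
$$
on $\T_2$. It maps the segment at $\vu$ onto an interval $I_\vu(\tau)$ which contains $f_\tau(\vu)$ and has length $\asymp N^{-\rho}\asymp1/U$.

\subsubsection{Concluding the proof}
We average over $\tau$, as in Kaufman's proof of the projection theorem~\cite{Kauf}. Let $\Phi(\tau,z)$ be the number of $\vu\in\cU$ with $z\in I_\vu(\tau)$. Then $\iint\Phi\gg1$. We claim that $\iint\Phi^2\ll1$.

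The intervals of $\vu=(x,y)$ and $\vu'=(x',y')$ can meet only if $f_\tau(\vu)-f_\tau(\vu')\ll1/U$. If $x=x'$, this forces $\|y\|=\|y'\|$, so there are $O(U)$ such pairs. Otherwise $\Delta=|x-x'|\ge(2P)^{-2}\ge1/U$, and the admissible $\tau$ form a set of measure $O(1/(U\Delta))$. This set is empty unless $\|y\|-\|y'\|\ll\Delta^\rho$, which leaves $O(1+P^m\Delta^\rho)$ values of $y'$ for given $\vu$ and $x'$. Therefore
$$
\iint\Phi^2\ll1+\frac1U\max_x\sum_{x'\ne x}\left(\Delta^{-1}+P^m\Delta^{\rho-1}\right).
$$
The fractions $x'$ are $(2P)^{-2}$-separated. Hence $\sum\Delta^{-1}\ll P^2\log P$, and the terms with $\Delta\le1/P$ contribute $O(P^{2-\rho})$ to $\sum\Delta^{\rho-1}$. The other terms of the latter sum contribute $O(P)$ for each prime, and so $O(P^2/\log P)$ in total. The claim follows.

By the Cauchy--Schwarz inequality, the support of $\Phi$ has measure $\gg1$. It lies in a bounded rectangle which does not depend on $P$. So the pairs $(\tau,z)$ which lie in the support for infinitely many $P=2^i$ form a set of positive measure. By Fubini's theorem there are a $\tau$ and a set of $z$ of positive measure such that, for infinitely many $N$, the level set $f_\tau^{-1}(z)$ contains a point satisfying~\eqref{eq:segment}. Using both values of $m$, we obtain $\Omega_{k,\rho}\ge1-\rho/\kappa$.

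For $\rho=1$, all these points have $0<x<1/2$ and lie on the lines $y\equiv\pm(z-\tau x)\pmod1$. This gives the same bound for $\Omega_k^\R$. \qed

\subsection{Proof of Theorem~\ref{thm:theta}}
As in~\cite{BrSh}, we use the theorem of Duffin and Schaeffer~\cite[Theorem~I]{DuSch}, but we apply it to prime powers. It implies the following. If $\psi(q)\ge0$, $\sum\psi(q)=\infty$, and $\varphi(q)\ge q/2$ on the support of $\psi$, then almost every $c$ satisfies $|c-a/q|<\psi(q)/q$ for infinitely many reduced fractions $a/q$.

Take $\psi(p^k)=1/(100p)$ for primes $p>k$, and $\psi(q)=0$ otherwise. For each resulting fraction put
$$
N=10p^{k+1}\qquad\text{and}\qquad x=a/p^k-c.
$$
Then $|x|\le1/(10N)$ and $x+c=a/p^k$. By~\eqref{eq:near} with $G=1/p$,
$$
\left|\sum_{n=1}^N\e\left((x+c)n^k+xn\right)\right|\ge8p^k-4p^k\gg N^{k/(k+1)}.
$$
For almost every $c$ this holds for infinitely many $N$. \qed

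\subsection{Proof of Theorem~\ref{thm:Weyl}}
Fix $0<\mu<\theta-1$. Then $(k+1)\mu<k-2$, so~\eqref{eq:mut} holds for a large $t$. We use the notation of Section~\ref{sec:prog} and put $Z=2^kH$.

We have $k\alpha\notin\fM(Z)$. Indeed, if $|hk\alpha-b|\le ZN^{-k}$ with $1\le h\le Z$, then
$$
|hka-bq|\le qZN^{-k}+hk/q<1.
$$
This gives $q\mid hk$, which is impossible since $hk<q$. By Lemma~\ref{lem:good}, $D^{1+o(1)}$ elements of $\cD$ are good for $k\alpha$.

For a box $B$, let $n(B)$ count the pairs $(d,r)$ with $d$ good, $|r|\le C_0N$ and $B_F(d,r)=B$. The last two coordinates of the corresponding point are $d^{k-1}(k\alpha r+\alpha_{k-1})$ and $\alpha d^k$, where $\alpha_{k-1}$ is the coefficient of $T^{k-1}$ in $F$.

Fix good $d$ and $d'$, and let $(r_1,r_1')$ and $(r_2,r_2')$ be two solutions of $B_F(d,r)=B_F(d',r')$. Subtracting the two relations for the $(k-1)$-th coordinate removes $\alpha_{k-1}$. So Lemma~\ref{lem:elim} applies, with both real numbers equal to $k\alpha$, and with $v=r_1-r_2$ and $v'=r_1'-r_2'$. It gives
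$$
d(r_1'-r_2')=d'(r_1-r_2).
$$
Thus $r$ determines $r'$, and $r$ lies in one class modulo $d/\gcd(d,d')$. So there are $O(N\gcd(d,d')/D)$ solutions, and
$$
\sum_Bn(B)^2\ll\frac ND\sum_{d,d'\le C_0D}\gcd(d,d')\ll ND\log N.
$$

Now sum~\eqref{eq:average} over the good $d$. Since $n(B)^{K/(K-1)}\le n(B)^2$, H\"older's inequality and Lemma~\ref{lem:boxes} give
$$
D^{1+o(1)}\left|\sum_{n=1}^N\e(F(n))\right|\le\frac1L\sum_Bn(B)V(B)\le(ND)^{1-1/K+o(1)}.
$$
The sum is therefore at most $N^{1-(1+\mu)/K+o(1)}$. We finish by letting $\mu\to\theta-1$. \qed

\section{Comments}

By Lemma~\ref{lem:major}, the major arcs cannot give a better lower bound than that of Theorem~\ref{thm:main}. The number $\kappa$ enters there as a convergence exponent for the singular series of the pair $(T,\omega(T))$; for monomials such exponents are studied in~\cite{ACK}. When $k=2$ and $\rho=1$, the lower bound can also be deduced from the dimension formula of~\cite{BCS-HD} and the projection theorem. We expect the lower bound to be the truth in all cases.

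\begin{conj}\label{conj}
For all $k\ge2$ and $0<\rho\le1$ we have $\Omega_{k,\rho}=1-\rho/\max\{6,k+2\}$.
\end{conj}

We have proved this only for $\rho\le\kappa\,\sigma(k,\rho)$. For $\rho=1$ the first open case is
$$
5/6\le\Omega_{4,1}\le7/8,
$$
and for large $k$ the saving is only known to lie between $(3+o(1))/k^2$ and $1/(k+2)$. The difficulty is entirely on the minor arcs. Our argument uses about $N^\rho$ points and at most about $N^2$ progressions, so Lemma~\ref{lem:boxes} cannot give it a saving larger than $(2+\rho)/K$. By~\eqref{eq:sigma} this limit is reached asymptotically, and Conjecture~\ref{conj} needs a different input.

The covering statement~\eqref{eq:cover} does not involve $f$, so it applies to other families of curves too. For example, the centres of the circles of a fixed radius which meet a given cell form a set of area $O(1/N)$. Hence the upper bound of Theorem~\ref{thm:main} with $\rho=1$ holds along almost all circles of that radius. This improves~\cite[Theorem~1.3]{ChSh}.

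\end{document}
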